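\documentclass[11pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=2.8cm]{geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{exmp}{Example}[section]
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\p}{\partial}
\newcommand{\eps}{\varepsilon}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\dist}{\operatorname{dist}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\div}{\operatorname{div}}

\begin{document}

\title{Gel'fand's inverse problem for plate and polyharmonic equations
on Riemannian manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $P$ be any formally self-adjoint fourth order operator with the
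principal part of $\Delta_g^2$ on a smooth compact connected Riemannian
manifold $(M,g)$ with clamped boundary. We prove that the response operator
of the plate equation $\p_t^2u+Pu=0$, or the boundary spectral data, on an
arbitrary open part of the boundary determine $M$, $g$ and all coefficients
of $P$, up to an isometry and a gauge transformation. No assumption is made
on the geometry. The same holds for operators of order $2m$ with
perturbations of order at most $3m/2$, and for interior measurements on
closed manifolds.
\end{abstract}

\section{Introduction}

Inverse problems for biharmonic and polyharmonic operators have been studied
extensively, both in Euclidean domains and on manifolds, see
\cite{AY,Bar,BKS,Ike,KLU,KP,Yan}. The basic example is a thin isotropic
plate $M\subset\R^2$, whose deflection $u$ obeys the Kirchhoff--Love equation
\begin{equation}\label{eq_plate}
\rho\,\p_t^2u+\sum_{i,j}\p_i\p_j\big(D(1-\sigma)\p_i\p_ju
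+D\sigma\delta_{ij}\Delta u\big)-\div(S\nabla u)+ku=0 .
\end{equation}
The density $\rho$, the bending stiffness $D$, the Poisson ratio $\sigma$,
the symmetric prestress tensor $S$ and the stiffness $k$ of the foundation
all depend on the point. One shakes the plate along a part $\Gamma$ of its
edge, keeping the rest clamped, and records the moments and forces on
$\Gamma$.

In invariant terms, \eqref{eq_plate} is an equation $\p_t^2u+Pu=0$ in which
$P$ is self-adjoint and has the principal part of $(-\Delta_g)^m$, with $m=2$
and $g=(\rho/D)^{1/2}dx^2$. The inverse problem is to find the manifold $M$,
the metric $g$ and the lower order terms of $P$ from the measurements on
$\Gamma$. Equivalently, the data are the eigenvalues of $P$ and the Cauchy
data of the eigenfunctions on $\Gamma$. For $m=1$ this is Gel'fand's problem
\cite{Gel}. It was solved for potentials in $\R^n$ in \cite{NSU,Nov}, and on
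arbitrary compact manifolds by the boundary control method of Belishev and
Kurylev \cite{Bel,BK} together with Tataru's unique continuation theorem
\cite{Tat}. See \cite{KKLbook} for an account and \cite{HL} for a recent
extension to singular spaces.

For $m\ge2$ the results are much more limited. The closest one is the
Borg--Levinson theorem of Krupchyk and P\"aiv\"arinta \cite{KP}, where a
potential added to a known operator with constant coefficients is found from
spectral data on the whole boundary. At a fixed frequency, lower order
perturbations of $(-\Delta)^m$ have been recovered in Euclidean domains
\cite{BKS,Ike,KLU}, and first order perturbations on conformally transversally
anisotropic manifolds with an injective transversal ray transform
\cite{AY,Yan}. In these works the manifold and the principal part are known
and are of a special form. The recently announced solution of the smooth
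anisotropic Calder\'on problem \cite{OAI} concerns the case $m=1$. The
boundary control method is not available for $m\ge 2$, because it measures
distances by travel times, and \eqref{eq_plate} has infinite speed of
propagation. To our knowledge, the determination of a general metric has been
open for $m\geq 2$, even for the clamped operator $\Delta_g^2$ without lower
order terms.

Here we solve the problem for $m=2$, with arbitrary self-adjoint lower order
terms, on every compact connected manifold and for every $\Gamma$. For
$m\ge3$ we solve it for perturbations of order at most $3m/2$, which is the
range of Protter's unique continuation theorem \cite{Pro}. Principal symbols
that are not powers of a quadratic form are not covered.

Our starting point is an idea of Krupchyk, Kurylev and Lassas \cite{KKL}.
For the anisotropic Maxwell system, where the boundary control method is not
available either, they average the waves over an infinite time interval. This
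projects the waves onto the harmonic fields, which can be controlled from
$\Gamma$ by elliptic unique continuation alone, and the inner products of the
projections give the Betti numbers. We run this argument in every eigenspace.
For two systems with the same data it yields a unitary operator $U$ with
$P_2U=UP_1$.

The new step is to prove that $U$ is local. Its kernel satisfies an equation
with the principal part of $\Delta_x^m-\Delta_y^m$. We show that every
exterior conormal $(\nu_x,\nu_y)$ to the support of the kernel satisfies
$|\nu_x|=|\nu_y|$, as Holmgren's theorem would predict for analytic
coefficients. Thus the missing finite speed of propagation reappears between
the variables $x$ and $y$. The equation for an intertwining kernel goes back
to Gel'fand and Levitan \cite{GL}; see \cite{Suz} for its ultrahyperbolic
form. In our proof the semigroup $e^{-tP}$ takes the role of the Gaussian
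multiplier in \cite{Tat}, and second order Carleman estimates
\cite[Chapter VIII]{Hor} are iterated as in \cite{Pro}.

Section 2 fixes the setting, states the results and gives two examples. The
theorem on boundary data is proved in Section 3. Section 4 treats interior
data and Euclidean domains.

\section{Preliminaries and statement of the main results}

\subsection{Operators of polyharmonic type}

Let $(M,g)$ be a smooth compact connected Riemannian manifold of dimension
$n\ge2$, with interior $M^\circ$ and possibly empty boundary. Fix an integer
$m\ge2$. A scalar differential operator $P$ is of \emph{polyharmonic type} if
it is symmetric on $C_0^\infty(M^\circ)$ in $L^2(M,dV_g)$ and
\begin{equation}\label{eq_P}
P=L^m+A .
\end{equation}
Here $L$ is a second order operator with principal symbol $|\xi|_g^2$, the
order of $A$ is at most $3m/2$, and both have complex coefficients in
$C^\infty(M)$. When $m=2$, every symmetric operator with smooth coefficients
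and principal symbol $|\xi|_g^4$ is of this type.

We embed $M$ in a closed connected $n$-manifold $\widehat M$ and extend $g$,
$L$, $A$ to it. Then \eqref{eq_P} defines an extension $\widehat P$ of $P$,
which need not be symmetric outside $M$. Distances are measured in
$\widehat M$, and functions on $M$ are extended by zero.

\subsection{Function spaces and the heat semigroup}

With the domain $\D(P)=H^{2m}(M)\cap H^m_0(M)$, the operator $P$ is
self-adjoint and bounded below. It has eigenvalues
$\lambda_1\le\lambda_2\le\dots$ and an orthonormal basis of eigenfunctions
$\phi_k\in C^\infty(M)$. By Weyl's law and elliptic regularity, every Sobolev
norm on $M\times M$ of the kernel of $e^{-tP}$ is bounded by a power of $1/t$
as $t\to0$.

Let $r$ be the distance to $\p M$. In boundary normal coordinates put
$\gamma v=(\p_r^jv|_{\p M})_{j=0}^{m-1}$. Integration by parts gives
\begin{equation}\label{eq_green}
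(Pu,v)-(u,Pv)=\int_{\p M}Nu\cdot\overline{\gamma v},
\qquad u\in\D(P),\ v\in C^\infty(M).
\end{equation}
This defines the \emph{Neumann data} $Nu=(N_ju)_{j=0}^{m-1}$, which are
densities on $\p M$. The density $N_ju$ equals $\pm\p_r^{2m-1-j}u\,dS_g$ plus
tangential operators applied to $\p_r^iu$, $m\le i<2m-1-j$. The sign depends
only on $m$ and $j$. In particular,
\begin{equation}\label{eq_top}
N_{m-1}u=\pm\,\p_r^mu\,dS_g .
\end{equation}
The map $N$ is continuous from $\D(P)$ to $L^2$, and by its triangular form
its range contains all smooth data. By \eqref{eq_green}, the extension of
$u\in\D(P)$ by zero satisfies
\begin{equation}\label{eq_jump}
(\widehat Pu-Pu,v)=-\int_{\p M}Nu\cdot\overline{\gamma v},
\qquad v\in C^\infty(\widehat M).
\end{equation}

Set $\beta=1/(2m-1)$. We recall an off-diagonal estimate of Davies \cite{Dav}.

\begin{lem}\label{lem_davies}
There is $c>0$ such that for all disjoint closed sets $X,Y\subset M$,
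\[
\|1_Xe^{-tP}1_Y\|_{L^2\to L^2}\le
C_{X,Y}\exp\big(-c\dist(X,Y)^{1+\beta}t^{-\beta}\big),\qquad 0<t\le1 .
\]
\end{lem}

\begin{proof}
Let $d=\dist(X,Y)$. Take a smooth $\psi$ with $|d\psi|\le2$, $\psi\le0$ on
$Y$ and $\psi\ge d$ on $X$. G\aa rding's inequality and interpolation give
\[
\Re(e^{\tau\psi}Pe^{-\tau\psi}u,u)\ge-C_0\tau^{2m}\|u\|^2,
\qquad u\in\D(P),\ \tau\ge\tau_0(\psi).
\]
The constant $C_0$ does not depend on $\psi$, since the terms containing
higher derivatives of $\psi$ have total order less than $2m$ in $(\tau,\p)$.
Hence $\|e^{\tau\psi}e^{-tP}e^{-\tau\psi}\|\le e^{C_0t\tau^{2m}}$, and the
norm in question is at most $e^{-\tau d+C_0t\tau^{2m}}$. For small $t$ choose
$\tau=(d/(2C_0t))^\beta$.
\end{proof}

\subsection{Data for the inverse problems}

Let $\Gamma\subset\p M$ be open and nonempty, and assume that $\lambda_1>0$.
For $f\in C_0^\infty(\Gamma\times\R_-;\C^m)$, let $u^f$ be the smooth
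solution of
\begin{equation}\label{eq_ibvp}
(\p_t^2+P)u=0\ \text{ in }M\times\R,\qquad \gamma u=f,\qquad
u=0\ \text{ for }t\ll0 .
\end{equation}
For $t>0$ we have $u^f(t)\in\D(P)$, and we define the \emph{response operator}
by
\[
R_\Gamma f=Nu^f|_{\Gamma\times\R_+}.
\]
The \emph{boundary spectral data} are the pairs $(\lambda_k,N\phi_k|_\Gamma)$,
$k\ge1$. When we say that two manifolds have a set in common, we mean that
its two copies are identified by a given diffeomorphism. It is not assumed to
be an isometry.

\begin{thm}\label{thm_main}
Let $P_1,P_2$ be positive operators of polyharmonic type and of order $2m$ on
$(M_1,g_1)$, $(M_2,g_2)$, and let $\Gamma$ be a common nonempty open subset
of the boundaries. The following are equivalent.
\begin{itemize}
\item[(i)] The response operators on $\Gamma$ coincide.
\item[(ii)] The boundary spectral data on $\Gamma$ coincide for some
orthonormal bases of eigenfunctions.
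\item[(iii)] There are an isometry $\Phi:M_1\to M_2$ and a function
$a\in C^\infty(M_1)$, $|a|=1$, such that
\[
\Phi^*P_2=aP_1a^{-1},\qquad \Phi|_\Gamma=\mathrm{id},\qquad
\gamma(a-1)|_\Gamma=0 .
\]
\end{itemize}
\end{thm}

Positivity is irrelevant for the equivalence of (ii) and (iii), since the
same constant can be added to both operators. In Euclidean domains the
ambiguity in (iii) disappears.

\begin{cor}\label{cor_main}
In Theorem \ref{thm_main}, let $M_1,M_2\subset\R^n$ be smooth compact domains
which coincide near $\Gamma$, let $g_1,g_2$ be conformal to the Euclidean
metric, and let $P_1,P_2$ have real coefficients. If (i) or (ii) holds, then
$M_1=M_2$ and $P_1=P_2$.
\end{cor}

Our second theorem concerns interior measurements and includes closed
manifolds.

\begin{thm}\label{thm_int}
Let $P_1,P_2$ be operators of polyharmonic type and of order $2m$, and let
$V$ be a common nonempty open subset of $M_1^\circ$ and $M_2^\circ$. Assume
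that $\lambda_k^1=\lambda_k^2$ and $\phi_k^1|_V=\phi_k^2|_V$ for all $k$. Then
$\Phi^*P_2=aP_1a^{-1}$ for an isometry $\Phi:M_1\to M_2$ and a smooth function
$a$, $|a|=1$, with $\Phi=\mathrm{id}$ and $a=1$ on $V$.
\end{thm}

\subsection{Examples}

\begin{exmp}
Multiplying $u$ by $(\rho\,dx/dV_g)^{1/2}$ turns \eqref{eq_plate} into
$\p_t^2u+Pu=0$, where $P$ is real and of polyharmonic type. Suppose that the
plate is stable, that is $P>0$, and that its coefficients are known near
$\Gamma$, so that the physical measurements give $R_\Gamma$. By Corollary
\ref{cor_main}, measurements on an arbitrarily short arc determine the shape
of the plate, including all its clamped holes, the ratio $D/\rho$, and the
whole operator $P$.
\end{exmp}

\begin{exmp}
The Paneitz operator of a closed manifold of dimension $n\ge3$ is
self-adjoint and equals $\Delta_g^2$ plus terms of order at most two. By
Theorem \ref{thm_int}, its eigenvalues and the restrictions of its
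eigenfunctions to any open set determine $(M,g)$.
\end{exmp}

\section{Proof of Theorem \ref{thm_main}}

\subsection{Inner products}

For $\lambda>0$ and $F\in C_0^\infty(\Gamma;\C^m)$, define
$T_\lambda F\in\ker(P-\lambda)$ by
\begin{equation}\label{eq_T}
(T_\lambda F,\phi)=\int_\Gamma F\cdot\overline{N\phi},
\qquad\phi\in\ker(P-\lambda).
\end{equation}
As in \cite{KKL}, inner products are found by averaging in time.

\begin{lem}\label{lem_inner}
The operator $R_\Gamma$ determines $(T_\lambda F,T_\lambda G)$ for all
$\lambda$, $F$, $G$.
\end{lem}

\begin{proof}
Let $\kappa=\sqrt\lambda$, $\kappa_k=\sqrt{\lambda_k}$ and
$b_k(F)=\int_\Gamma F\cdot\overline{N\phi_k}$. Take $f=\alpha(t)F$, where
$\alpha\in C_0^\infty(\R_-)$ has Fourier transform $\hat\alpha(\kappa)\ne0$.
By \eqref{eq_green}, the coefficients $c_k(t)=(u^f(t),\phi_k)$ satisfy
$c_k''+\lambda_kc_k=\alpha\, b_k(F)$. Thus, for $t>0$,
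\[
\int_\Gamma R_\Gamma f(t)\cdot\overline G=\sum_k b_k(F)\overline{b_k(G)}\,
\frac{e^{i\kappa_kt}\hat\alpha(\kappa_k)-e^{-i\kappa_kt}\hat\alpha(-\kappa_k)}
{2i\kappa_k}.
\]
The series converges absolutely and uniformly, because $\hat\alpha$ decays
rapidly. Therefore
\[
\lim_{T\to\infty}\frac1T\int_0^Te^{-i\kappa t}
\int_\Gamma R_\Gamma f(t)\cdot\overline G\,dt
=\frac{\hat\alpha(\kappa)}{2i\kappa}\,(T_\lambda F,T_\lambda G).\qedhere
\]
\end{proof}

\subsection{Unique continuation in two sets of variables}

We write $w=(x,y)$ for points of $\mathcal M=\widehat M_2\times\widehat M_1$.
Let $P_x=L_x^m+A_x$ be $\widehat P_2$ acting in $x$, and let $P_y=L_y^m+A_y$
be the complex conjugate of $\widehat P_1$ acting in $y$. A covector
$\nu=(\nu_x,\nu_y)\ne0$ is an \emph{exterior conormal} to a closed set $Z$ at
$w_0\in Z$ if $\nu=d\varrho_0(w_0)$ for a smooth real function $\varrho_0$
with $\varrho_0(w_0)=0$ and $\varrho_0\le0$ on $Z$ near $w_0$.

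\begin{prop}\label{prop_uc}
Let $K\in C^1((0,1];L^2(\mathcal M))$ converge to a distribution $K_0$ as
$t\to0$. Let $Z=\supp K_0$ and $w_0\in Z$. Assume that there are
$c_0,c_1,k_0>0$ such that
\begin{itemize}
\item[(a)] for every compact $E\subset\mathcal M$,
\[
\|K(t)\|_{L^2(E)}\le
C_E\,t^{-k_0}\exp\big(-c_0\dist(E,Z)^{1+\beta}t^{-\beta}\big);
\]
\item[(b)] $(\p_t+P_x)K$ and $(\p_t+P_y)K$ are $O(\exp(-c_1t^{-\beta}))$ in
$H^{-2m}$ on a neighborhood of $w_0$.
\end{itemize}
Then every exterior conormal to $Z$ at $w_0$ satisfies
$|\nu_x|_{g_2}=|\nu_y|_{g_1}$.
\end{prop}

Since $L_x$ and $L_y$ commute, we have the exact factorization
\begin{equation}\label{eq_factor}
P_x-P_y=\prod_{\omega^m=1}(L_x-\omega L_y)+A_x-A_y .
\end{equation}
The principal symbols of the factors are the quadratic forms
\[
\ell_\omega(w,\zeta)=g_2^{-1}(\zeta_x,\zeta_x)-\omega\,g_1^{-1}(\zeta_y,\zeta_y).
\]

\begin{lem}\label{lem_roots}
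Let $\xi,\nu$ be real covectors at $w$ with $|\nu_x|\ne|\nu_y|$. Then the
non-real roots of $z\mapsto\ell_\omega(w,\xi+z\nu)$ are simple.
\end{lem}

\begin{proof}
For $\omega=1$ the polynomial is real and of degree exactly two, so the claim
is clear. For $\omega\ne1$ put $c=1-\bar\omega$. Then
$\Re c=\Re(-c\omega)>0$, so $\Re(c\ell_\omega)$ is positive definite on real
covectors. If $\xi$ is a multiple of $\nu$, the only root is real. Otherwise,
deform the quadratic form $c\ell_\omega$ linearly to its real part. During the
deformation the polynomial has degree two and no real roots. At the end its
roots are conjugate. Hence there is one root in each open half-plane.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop_uc}]
Suppose that $\nu=d\varrho_0(w_0)$ is an exterior conormal with
$|\nu_x|\ne|\nu_y|$. We show that $K_0=0$ near $w_0$, which is a
contradiction. The sum of the two equations in (b) will control the high
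frequencies, and their difference the low ones. We use the semiclassical
calculus of \cite[Chapter 4]{Zw}.

\emph{Step 1. The weight.} Take product coordinates centered at $w_0$ and put
$\varrho=\varrho_0-|w|^2$. On a small closed coordinate ball $B_0$ we have
$|d_x\varrho|\ne|d_y\varrho|$ and $\dist(w,Z)\ge c\varrho_0(w)$. For small
$\eps>0$ let
\begin{gather*}
\Omega=\{(w,s)\in B_0\times\R:\ \varrho>-\eps/4,\ \varrho_0<\eps/4,\
|s-1|<1/2\},\\
\psi(w,s)=\varrho+\varrho^2/\eps-16\eps(s-1)^2 .
\end{gather*}
On $\Omega$ we have $|w|^2<\eps/2$ and $|\varrho|<\eps/4$. Hence
\begin{equation}\label{eq_psi}
\psi\le 5\eps/16,\qquad|\p_s\psi|\le16\eps,\qquad
d_w\psi=\tau\,d\varrho\quad\text{with }\tau=1+2\varrho/\eps\in[1/2,3/2].
\end{equation}
Choose $\chi\in C_0^\infty(\Omega)$ equal to $1$ near the set where
$\varrho\ge-\eps/8$, $\varrho_0\le\eps/8$ and $|s-1|\le1/4$. With a small
parameter $h>0$, set
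\[
t=b\eps h^{2m-1}s,\qquad v(w,s)=\chi\, e^{\psi/h}K(w,t).
\]
The constant $b>0$ is chosen first, then $\eps$, and finally $h\to0$.
Constants may depend on $\eps$ unless we say otherwise.

By (a), the $L^2$ norm of $K$ on $\Omega\cap\{\varrho_0\ge\eps/8\}$ is at most
a power of $1/h$ times $\exp(-c'b^{-\beta}\eps/h)$, where $c'>0$ is
independent of $b$ and $\eps$. Fix $b$ so that $c'b^{-\beta}\ge1$. On the rest
of $\supp d\chi$, either $\varrho\le-\eps/8$ or $|s-1|\ge1/4$, and in both
cases $\psi\le-7\eps/64$. It follows that
\begin{equation}\label{eq_cut}
\|e^{\psi/h}K\|_{L^2(\supp d\chi)}=O(e^{-\eps/(10h)}).
\end{equation}
Put $\|u\|_*=\|\langle hD_w\rangle^{-2m}u\|_{L^2(dw\,ds)}$ and
\[
Q_x=h\p_s-\p_s\psi+b\eps\,e^{\psi/h}h^{2m}P_xe^{-\psi/h},
\]
and define $Q_y$ in the same way. The commutators of $Q_x,Q_y$ with $\chi$ are
controlled by \eqref{eq_cut}. The errors in (b) contribute
$O(\exp((\eps-c\eps^{-\beta})/h))$, with $c>0$ independent of $\eps$. So for
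small $\eps$,
\begin{equation}\label{eq_quasi}
\|Q_xv\|_*+\|Q_yv\|_*=O(e^{-\eps/(10h)}).
\end{equation}
Below, $\mathcal E$ denotes any quantity of size
$O(e^{-\eps/(10h)})+O(h^\infty)\|v\|_*$.

\emph{Step 2. High frequencies.} Let $(\xi,s^*)$ be dual to $(w,s)$. The
operator $P_x+P_y$ has a positive elliptic principal symbol on $\mathcal M$.
By \eqref{eq_psi}, the real part of the semiclassical principal symbol of
$Q_x+Q_y$ is at least $\eps(c|\xi|^{2m}-C)$ over $\Omega$, with $c,C>0$
independent of $\eps$. Its imaginary part is
$2s^*+O(\langle\xi\rangle^{2m})$. Thus there is $\Lambda$, \emph{independent
of $\eps$}, such that $Q_x+Q_y$ is elliptic over $\Omega$ in the region
$|\xi|\ge\Lambda$, for the order function
$\langle\xi\rangle^{2m}+\langle s^*\rangle$. Let
$\theta_0\in C_0^\infty(\{|\xi|<2\Lambda\})$ equal $1$ near
$\{|\xi|\le\Lambda\}$. A microlocal parametrix and \eqref{eq_quasi} give
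\begin{equation}\label{eq_high}
\|(1-\theta_0(hD_w))v\|_*\le\mathcal E .
\end{equation}
Let $\theta\in C_0^\infty(\{|\xi|<3\Lambda\})$ equal $1$ for
$|\xi|\le2\Lambda$, let $\chi_1\in C_0^\infty(\Omega)$ equal $1$ near
$\supp\chi$, and put $v_1=\chi_1\theta(hD_w)v$. The operator $Q_x-Q_y$
contains no derivative in $s$. The symbol expansion of its commutator with
$\chi_1\theta(hD_w)$ has compact support in $\xi$ and vanishes near
$\supp\chi\times\supp\theta_0$. Hence \eqref{eq_quasi} and \eqref{eq_high}
imply
\begin{equation}\label{eq_v1}
\|v-v_1\|_*+\|(Q_x-Q_y)v_1\|_{L^2}\le\mathcal E .
\end{equation}

\emph{Step 3. Low frequencies.} Now $s$ is only a parameter. Up to errors
$O(h^\infty)\|v\|_*$, the function $v_1$ is microlocalized in the compact set
$\mathcal K=\supp\chi_1\times\{|\xi|\le3\Lambda\}$. The same holds for any
function $u$ obtained from $v_1$ by applying a semiclassical differential
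operator in $w$. Let
\[
S_\omega=e^{\psi/h}h^2(L_x-\omega L_y)e^{-\psi/h}.
\]
Its principal symbol is $\ell_\omega(w,\zeta)$ with
$\zeta=\xi+i\tau\,d\varrho$. By Lemma \ref{lem_roots} and compactness, there
is $c_2>0$, independent of $\eps$, such that
\[
|\p_\zeta\ell_\omega(w,\zeta)\cdot d\varrho|^2\ge c_2\quad\text{if }
\ \ell_\omega(w,\zeta)=0,\ \ w\in B_0,\ \ |\xi|\le3\Lambda,\ \
\tfrac12\le\tau\le\tfrac32 .
\]
Since $\psi''_{ww}=2\eps^{-1}d\varrho\otimes d\varrho+\tau\varrho''$, the
principal symbol of $h^{-1}[S_\omega^*,S_\omega]$ on $\mathcal K$ is
\[
e_\omega=2\psi''_{ww}(\p_\zeta\ell_\omega,\overline{\p_\zeta\ell_\omega})+O(1)
=4\eps^{-1}|\p_\zeta\ell_\omega\cdot d\varrho|^2+O(1),
\]
where $O(1)$ is uniform in $\eps$. For small $\eps$ we get
$e_\omega>3c_2/\eps$ at the zeros of $\ell_\omega(w,\zeta)$ in $\mathcal K$.
Then $\mu|\ell_\omega|^2+e_\omega>3c_2/\eps$ on all of $\mathcal K$ for some
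large $\mu=\mu(\eps)$. For $u$ as above and small $h$, G\aa rding's inequality
yields
\[
\frac2h\|S_\omega u\|^2\ge
\mu\|S_\omega u\|^2+\frac1h([S_\omega^*,S_\omega]u,u)
\ge\frac{2c_2}{\eps}\|u\|^2-O(h^\infty)\|v\|_*^2 .
\]
Applying this $m$ times, we obtain
\[
\Big\|\prod_{\omega^m=1}S_\omega v_1\Big\|\ge
(c_2h/\eps)^{m/2}\|v_1\|-O(h^\infty)\|v\|_* .
\]
On the other hand, $A_x-A_y$ has order at most $3m/2$, and $\zeta$ is bounded
on $\mathcal K$ uniformly in $\eps$. So for small $h$,
\[
\|e^{\psi/h}h^{2m}(A_x-A_y)e^{-\psi/h}v_1\|\le
C_1h^{m/2}\|v_1\|+O(h^\infty)\|v\|_*,
\]
with $C_1$ independent of $\eps$. Fix $\eps$ so small that also
$(c_2/\eps)^{m/2}>C_1+1$. Then \eqref{eq_factor} and \eqref{eq_v1} give
$\|v\|_*\le h^{-m/2}\mathcal E$. Absorbing the term $O(h^\infty)\|v\|_*$, we
arrive at
\begin{equation}\label{eq_small}
\|v\|_*=O(h^{-m/2}e^{-\eps/(10h)}).
\end{equation}

\emph{Step 4. Conclusion.} On a product neighborhood of $(w_0,1)$ we have
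$\chi=1$ and $\psi>-\eps/20$. Let $\eta(w)\eta_1(s)$ be a test function
supported there, with $\int\eta_1=1$. By \eqref{eq_small},
\[
\Big|\iint K(w,b\eps h^{2m-1}s)\,\eta(w)\eta_1(s)\,dw\,ds\Big|
\le Ce^{\eps/(20h)}\|v\|_*\to0 .
\]
The left side tends to $|\langle K_0,\eta\rangle|$. Thus $K_0=0$ near $w_0$.
\end{proof}

\subsection{Controllability of the eigenspaces}

The elliptic unique continuation that we need is of Protter's type. It also
follows from Proposition \ref{prop_uc}.

\begin{lem}\label{lem_control}
The operator $T_\lambda$ maps $C_0^\infty(\Gamma;\C^m)$ onto
$\ker(P-\lambda)$.
\end{lem}

\begin{proof}
The eigenspace is finite dimensional. If the claim fails, then by \eqref{eq_T}
there is an eigenfunction $\phi\ne0$ with $N\phi|_\Gamma=0$. By
\eqref{eq_jump}, $\widehat P\phi=\lambda\phi$ near $M^\circ\cup\Gamma$.

The set $\supp\phi$ has an exterior conormal $\nu_0$ at some point
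$x_0\in M^\circ\cup\Gamma$. Indeed, if it meets $\Gamma$, we use the conormal
to $\p M$. Otherwise it is a proper subset of the connected manifold $M$, and
it can be touched by a small ball in $M^\circ$. Take
$y_0\in M^\circ\cap\supp\phi$ and $P_1=P_2=P$. The function
$K=e^{-t\lambda}\phi(x)\overline{\phi(y)}$ satisfies the hypotheses of
Proposition \ref{prop_uc} at $(x_0,y_0)$, but its support has the exterior
conormal $(\nu_0,0)$ there. This is a contradiction.
\end{proof}

Assume (i). By Lemmas \ref{lem_inner} and \ref{lem_control}, the rule
$T^1_\lambda F\mapsto T^2_\lambda F$ defines a unitary map from
$\ker(P_1-\lambda)$ onto $\ker(P_2-\lambda)$ for every $\lambda$. By
\eqref{eq_T}, it preserves the Neumann data on $\Gamma$. This proves (ii).

From now on assume (ii), and define a unitary operator
$U:L^2(M_1)\to L^2(M_2)$ by $U\phi_k^1=\phi_k^2$. Then $U\D(P_1)=\D(P_2)$ and
\begin{equation}\label{eq_U}
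P_2Uf=UP_1f,\qquad N^2Uf|_\Gamma=N^1f|_\Gamma,\qquad f\in\D(P_1).
\end{equation}
If $f\in C_0^\infty(M_1^\circ)$, then $Uf$ lies in the domain of every power
of $P_2$. So $Uf$ is smooth on $M_2$ and vanishes on $\p M_2$.

\subsection{The support of the kernel}\label{sec_support}

Let $Z\subset M_2\times M_1$ be the support of the Schwartz kernel of $U$,
viewed as a distribution on $\mathcal M$. Exchanging the two manifolds
replaces $U$ by $U^*$ and $Z$ by its transpose, so every statement below has a
symmetric counterpart. Put
\[
\mathcal O=\big((M_2^\circ\cup\Gamma)\times(M_1^\circ\cup\Gamma)\big)
\setminus\{(p,p):p\in\Gamma\}.
\]

\begin{lem}\label{lem_conormal}
At the points of $Z\cap\mathcal O$, all exterior conormals to $Z$ satisfy
$|\nu_x|=|\nu_y|$. Moreover,
$Z\cap\mathcal O\subset M_2^\circ\times M_1^\circ$.
\end{lem}

\begin{proof}
We apply Proposition \ref{prop_uc} to
\[
K(x,y,t)=\sum_ke^{-t\lambda_k}\phi_k^2(x)\overline{\phi_k^1(y)},
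\]
which is the kernel of $H_2UH_1$, where $H_j=e^{-tP_j/2}$. The
Hilbert--Schmidt norms of $H_j$ are $O(t^{-k_0})$ for some $k_0$. This gives
(a) when $E$ meets $Z$.

Let $d=\dist(E,Z)>0$ and $(x,y)\in E$. Let $X,Y$ be the balls of radius $d/8$
about $x,y$, and $X',Y'$ the open balls of radius $d/2$. Then
$1_{X'}U1_{Y'}=0$, so
\[
1_XH_2UH_11_Y=1_XH_2(1-1_{X'})\,UH_11_Y+1_XH_21_{X'}U\,(1-1_{Y'})H_11_Y .
\]
In each term we estimate one semigroup by Lemma \ref{lem_davies} and the other
in the Hilbert--Schmidt norm. Covering $E$ by finitely many sets $X\times Y$
proves (a).

Let $(x_0,y_0)\in\mathcal O$. If $x_0\in M_2^\circ$, then $(\p_t+P_x)K=0$ near
this point. If $x_0\in\Gamma$, then by \eqref{eq_jump} the local $H^{-2m}$
norm of $(\p_t+P_x)K$ is bounded by the local $L^2$ norm of $N^2_xK$ on
$\Gamma\times M_1$. By (ii), $N^2_xK=N^1_xk_1$ there, where $k_1$ is the
kernel of $e^{-tP_1}$. Now $x_0$ and $y_0$ are distinct points of $M_1$. So
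the estimate (a), applied to the identity operator on $M_1$, shows that
$k_1=O(\exp(-ct^{-\beta}))$ in $L^2$ near $(x_0,y_0)$. All Sobolev norms of
$k_1$ on $M_1\times M_1$ grow at most polynomially in $1/t$. By
interpolation, the derivatives of $k_1$, and hence $N^1_xk_1$, obey the same
bound with a smaller $c$. The equation in $y$ is treated in the same way,
using the kernel of $e^{-tP_2}$. This proves (b) and the first claim.

A point of $Z$ with $x\in\Gamma$ or $y\in\Gamma$ has an exterior conormal with
one component zero, because $Z\subset M_2\times M_1$. This gives the second
claim.
\end{proof}

The next lemma is our substitute for the finite speed of propagation. We write
$d_j$ for the distance on $\widehat M_j$.

\begin{lem}\label{lem_speed}
Let $(x,y)\in Z$, $y'\in M_1$ and $l=d_1(y,y')$. Assume that $2l$ is less than
the injectivity radii of $\widehat M_1$ and $\widehat M_2$, and that the
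closed balls of radius $2l$ about $x$ and $y'$ meet the boundaries only in
$\Gamma$. Then there is $(x'',y'')\in Z$ with
\[
d_2(x,x'')+d_1(y',y'')\le l,
\]
such that either $y''=y'$ or $x''=y''\in\Gamma$.
\end{lem}

\begin{proof}
We may assume $l>0$. For $1/2<\vartheta<1$ and small $\delta>0$, let
$(x'',y'')$ minimize over $Z$ the function
\[
J(x'',y'')=\vartheta\sqrt{d_2(x,x'')^2+\delta^2}+\sqrt{d_1(y',y'')^2+\delta^2}.
\]
The minimum is at most $J(x,y)\le l+2\delta$. So the minimizer lies in the
product of the two open balls, where $J$ is smooth. Either $x''=y''\in\Gamma$,
or the minimizer belongs to $\mathcal O$. In the latter case $-dJ$ is zero or
an exterior conormal, and Lemma \ref{lem_conormal} gives
$|d_{y''}J|=|d_{x''}J|\le\vartheta$. This forces
$d_1(y',y'')\le\delta(1-\vartheta^2)^{-1/2}$. Let $\delta\to0$ and then
$\vartheta\to1$, passing to convergent subsequences.
\end{proof}

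\begin{lem}\label{lem_graph}
Let $B\subset M_1^\circ$ be open and connected, and let $\Psi$ be a
diffeomorphism of $B$ onto an open subset of $M_2^\circ$. Assume that
$x=\Psi(y)$ for all $(x,y)\in Z\cap(\Psi(B)\times B)$. Then there is
$a\in C^\infty(B)$ such that
\begin{equation}\label{eq_local}
(Uf)\circ\Psi=af\quad\text{on }B
\end{equation}
for all $f\in L^2(B)$. Either $a\equiv0$, or $\Psi$ is an isometry, $|a|$ is a
positive constant and $\Psi^*P_2=aP_1a^{-1}$. If $|a|=1$, then
\eqref{eq_local} holds for all $f\in L^2(M_1)$, and
\begin{equation}\label{eq_onto}
UL^2(B')=L^2(\Psi(B'))\quad\text{for all open }B'\subset B .
\end{equation}
\end{lem}

\begin{proof}
The map $f\mapsto(Uf)\circ\Psi$ is continuous from $L^2(B)$ to
$L^2_{\rm loc}(B)$ and does not increase supports. Hence it commutes with
multiplication by the indicator functions of coordinate cubes, and so it is
multiplication by a function $a$. This function is smooth, since $Uf$ is
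smooth for $f\in C_0^\infty(B)$.

By \eqref{eq_U}, $(\Psi^*P_2)\circ a=aP_1$. Let $G$ be a component of
$\{a\ne0\}$. Comparing principal symbols, we see that $\Psi^*g_2=g_1$ on $G$.
Thus both $P_1$ and $aP_1a^{-1}$ are symmetric on $G$ with respect to
$dV_{g_1}$, which means that $[P_1,|a|^2]=0$. The principal symbol of this
commutator shows that $|a|$ is constant on $G$. So $G$ is closed in $B$, and
$G=B$.

If $|a|=1$, then $f\mapsto(Uf)|_{\Psi(B)}$ is unitary from $L^2(B)$ onto
$L^2(\Psi(B))$. Since $U$ is unitary, it maps $L^2(B)$ onto $L^2(\Psi(B))$ and
maps their orthogonal complements onto each other. The last two claims follow.
\end{proof}

We shall also use the formula
\begin{equation}\label{eq_gauge}
aP_1a^{-1}-P_1=2m\,\langle a^{-1}da,d(-\Delta_{g_1})^{m-1}\,\cdot\,\rangle_{g_1}
+\text{terms of order}\le2m-2 .
\end{equation}
It shows that $a^{-1}da$, and hence $a$, is smooth up to the boundary wherever
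$\Psi$ extends as a diffeomorphism up to the boundary.

\subsection{Determination of the manifold and the operator}\label{sec_det}

Let $W\subset M_1^\circ$ be the union of all sets $B$ to which Lemma
\ref{lem_graph} applies with $|a|=1$. By \eqref{eq_onto}, the maps $\Psi$
agree on overlaps, and disjoint open sets have disjoint images. So they define
an injective local isometry $\Phi:W\to M_2^\circ$. The functions $a$ likewise
define one function on $W$. By \eqref{eq_onto} again, for $q\in W$ and
$(x,y)\in Z$,
\begin{equation}\label{eq_fibre}
y=q\quad\Longleftrightarrow\quad x=\Phi(q).
\end{equation}

\begin{lem}\label{lem_start}
The set $W$ contains the interior points of a neighborhood of $\Gamma$. There
$\Phi$ is the identity in boundary normal coordinates, and $a|_\Gamma=1$.
\end{lem}

\begin{proof}
Fix $p_0\in\Gamma$ and let $(x,y)\in Z$ be close to $(p_0,p_0)$. By Lemma
\ref{lem_conormal}, either $x=y\in\Gamma$ or both points are interior. In the
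second case apply Lemma \ref{lem_speed}, with $y'\in\Gamma$ the boundary point
nearest to $y$. If $y''=y'$, then $x''=y''$ by Lemma \ref{lem_conormal}. So in
either alternative there is $p\in\Gamma$ with
\[
d_2(x,p)+d_1(y',p)\le\dist(y,\p M_1).
\]
Thus $\dist(x,\p M_2)\le\dist(y,\p M_1)$, and by symmetry equality holds. It
follows that $p=y'$ and that $p$ is the boundary point nearest to $x$. Hence
$x$ and $y$ have the same boundary normal coordinates.

Lemma \ref{lem_graph} therefore applies to $B=\Gamma_0\times(0,r_0)$, where
$\Gamma_0$ is a small ball about $p_0$ in $\Gamma$ and $\Psi$ is the identity
in these coordinates. Let $f=r^m\eta$ with
$\eta\in C_0^\infty(\Gamma_0\times[0,r_0))$. Then $f\in\D(P_1)$, and
\eqref{eq_top}, \eqref{eq_U} and \eqref{eq_local} give
\[
\p_r^m(af)\,dS_{g_2}=m!\,\eta\,dS_{g_1}\quad\text{on }\Gamma_0 .
\]
So $a\not\equiv0$. Consequently $\Psi$ is an isometry, $a$ is smooth up to
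$\Gamma_0$, and the same identity shows that $a=1$ on $\Gamma_0$. The constant
$|a|$ is therefore $1$.
\end{proof}

\begin{lem}\label{lem_global}
If $W\ne\emptyset$, then $W=M_1^\circ$, the map $\Phi$ extends to an isometry
$M_1\to M_2$, and $a\in C^\infty(M_1)$.
\end{lem}

\begin{proof}
We show that the open set $W$ is closed in $M_1^\circ$. Let $y_k\in W$ tend to
$y_0\in M_1^\circ$. We may assume that $\Phi(y_k)\to x_0\in M_2$. Take
$f\in C_0^\infty(M_1^\circ)$ with $f(y_0)=1$. By \eqref{eq_local},
$|Uf(x_0)|=1$. Since $Uf$ vanishes on $\p M_2$, the point $x_0$ is interior.

Choose $l>0$ so that $10l$ is less than the injectivity radii and the
distances from $x_0,y_0$ to the boundaries. Fix $q=y_k$ and $p=\Phi(q)$ with
$d_1(q,y_0)<l$ and $d_2(p,x_0)<l$. Let
$(x,y)\in Z\cap(B(p,l)\times B(q,l))$. For $q'\in W$ close to $q$, Lemma
\ref{lem_speed} and \eqref{eq_fibre} give $d_2(x,\Phi(q'))\le d_1(y,q')$. The
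symmetric statement gives the opposite inequality, so
\[
d_2(x,\Phi(q'))^2=d_1(y,q')^2 .
\]
Differentiating in $q'$ at $q$, we find that $x=\Psi(y)$, where
$\Psi=\exp_p\circ\, d\Phi_q\circ\exp_q^{-1}$. Hence Lemma \ref{lem_graph}
applies to $B=B(q,l)$. Near $q$ we have $\Psi=\Phi$, so $|a|=1$. Thus
$y_0\in B(q,l)\subset W$.

It follows that $W=M_1^\circ$. The same argument for $U^*$ shows that $\Phi$
is onto $M_2^\circ$. An isometry of the interiors extends to their metric
completions. It preserves the distance to the boundary and the normal
geodesics, so it is smooth up to the boundary in boundary normal coordinates.
By \eqref{eq_gauge}, so is $a$.
\end{proof}

\begin{proof}[End of the proof of Theorem \ref{thm_main}]
We have seen that (i) implies (ii). Under (ii), Lemmas \ref{lem_start} and
\ref{lem_global} give all of (iii) except the condition on $\gamma(a-1)$.
Identify $M_1$ and $M_2$ by $\Phi$. Since $P_2=aP_1a^{-1}$ and $|a|=1$,
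formula \eqref{eq_green} yields
\begin{equation}\label{eq_last}
\int_{\p M}N^2(au)\cdot\overline{\gamma(av)}
=\int_{\p M}N^1u\cdot\overline{\gamma v},
\qquad u\in\D(P_1),\ v\in C^\infty(M).
\end{equation}
Take $v$ with $\supp\gamma v\subset\Gamma$. By \eqref{eq_U} we get
$\int_\Gamma N^1u\cdot\overline{\gamma((a-1)v)}=0$ for all $u$. As $N^1u$ can
be any smooth data, $\gamma(a-1)=0$ on $\Gamma$.

Conversely, assume (iii). Multiplication by $a$ takes the solution of
\eqref{eq_ibvp} for $P_1$ to the solution for $P_2$ with the same $f$. By
\eqref{eq_last}, it preserves the Neumann data on $\Gamma$. This is (i).
\end{proof}

\section{Proofs of Theorem \ref{thm_int} and Corollary \ref{cor_main}}

\begin{proof}[Proof of Theorem \ref{thm_int}]
Define $U$ by $U\phi_k^1=\phi_k^2$. Then \eqref{eq_U} holds with
$\Gamma=\emptyset$, and Subsection \ref{sec_support} and Lemma
\ref{lem_global} apply with this $\Gamma$. Expanding in eigenfunctions, we see
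that $(Uf)|_V=f|_V$ for all $f\in L^2(M_1)$. So Lemma \ref{lem_graph} applies
to each component of $V$, with $\Psi=\mathrm{id}$ and $a=1$. Thus
$V\subset W$, and Lemma \ref{lem_global} finishes the proof.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor_main}]
The isometry $\Phi$ from Theorem \ref{thm_main} is conformal for the Euclidean
metric. It fixes $\Gamma$ pointwise and preserves its inner side, so it
preserves orientation. If $n=2$, then $\Phi-\mathrm{id}$ is holomorphic and
vanishes on a boundary arc, hence identically. If $n\ge3$, then $\Phi$ is a
M\"obius transformation by Liouville's theorem. Since it fixes a piece of a
hypersurface pointwise and preserves orientation, it is the identity. Thus
$M_1=M_2$ and $P_2=aP_1a^{-1}$. The form $a^{-1}da$ is imaginary because
$|a|=1$, and it is real by \eqref{eq_gauge}. So $a$ is constant, and $a=1$.
\end{proof}

\begin{thebibliography}{99}

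\bibitem{AY} Assylbekov, Y., Yang, Y., \emph{Determining the first order
perturbation of a polyharmonic operator on admissible manifolds},
J. Differential Equations \textbf{262} (2017), 590--614.

\bibitem{Bar} Barcilon, V., \emph{On the uniqueness of inverse eigenvalue
problems}, Geophys. J. R. Astr. Soc. \textbf{38} (1974), 287--298.

\bibitem{Bel} Belishev, M., \emph{An approach to multidimensional inverse
problems for the wave equation}, Dokl. Akad. Nauk SSSR \textbf{297} (1987),
524--527.

\bibitem{BK} Belishev, M., Kurylev, Y., \emph{To the reconstruction of a
Riemannian manifold via its spectral data (BC-method)}, Comm. PDE \textbf{17}
(1992), 767--804.

\bibitem{BKS} Bhattacharyya, S., Krishnan, V., and Sahoo, S., \emph{Momentum
ray transforms and a partial data inverse problem for a polyharmonic
operator}, SIAM J. Math. Anal. \textbf{55} (2023).

\bibitem{Dav} Davies, E. B., \emph{Uniformly elliptic operators with
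measurable coefficients}, J. Funct. Anal. \textbf{132} (1995), 141--169.

\bibitem{Gel} Gel'fand, I. M., \emph{Some aspects of functional analysis and
algebra}, Proc. Internat. Congress of Mathematicians (Amsterdam, 1954),
Vol.~1, 253--276.

\bibitem{GL} Gel'fand, I. M., Levitan, B. M., \emph{On the determination of a
differential equation from its spectral function}, Izv. Akad. Nauk SSSR Ser.
Mat. \textbf{15} (1951), 309--360.

\bibitem{HL} Honda, S., Lu, J., \emph{Gel'fand's inverse problem under Ricci
curvature bounds}, preprint, arXiv:2602.14527.

\bibitem{Hor} H\"ormander, L., \emph{Linear partial differential operators},
Springer, Berlin, 1963.

\bibitem{Ike} Ikehata, M., \emph{A special Green's function for the biharmonic
operator and its application to an inverse boundary value problem}, Comput.
Math. Appl. \textbf{22} (1991), 53--66.

\bibitem{KKLbook} Katchalov, A., Kurylev, Y., and Lassas, M., \emph{Inverse
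boundary spectral problems}, Chapman \& Hall/CRC, Boca Raton, 2001.

\bibitem{KKL} Krupchyk, K., Kurylev, Y., and Lassas, M., \emph{Reconstruction
of Betti numbers of manifolds for anisotropic Maxwell and Dirac systems},
Comm. Anal. Geom. \textbf{18} (2010), 963--985.

\bibitem{KLU} Krupchyk, K., Lassas, M., and Uhlmann, G., \emph{Inverse
boundary value problems for the perturbed polyharmonic operator}, Trans. Amer.
Math. Soc. \textbf{366} (2014), 95--112.

\bibitem{KP} Krupchyk, K., P\"aiv\"arinta, L., \emph{A Borg--Levinson theorem
for higher order elliptic operators}, Int. Math. Res. Not. (2012), no.~6,
1321--1351.

\bibitem{NSU} Nachman, A., Sylvester, J., and Uhlmann, G., \emph{An
$n$-dimensional Borg--Levinson theorem}, Comm. Math. Phys. \textbf{115}
(1988), 595--605.

\bibitem{Nov} Novikov, R., \emph{A multidimensional inverse spectral problem
for the equation $-\Delta\psi+(v(x)-Eu(x))\psi=0$}, Funct. Anal. Appl.
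\textbf{22} (1988), 263--272.

\bibitem{OAI} OpenAI, \emph{Smooth anisotropic uniqueness in the Calder\'on
problem from one boundary patch}, preprint, 2026, github.com/openai/math.

\bibitem{Pro} Protter, M. H., \emph{Unique continuation for elliptic
equations}, Trans. Amer. Math. Soc. \textbf{95} (1960), 81--91.

\bibitem{Suz} Suzuki, T., \emph{Ultra-hyperbolic approach to some
multi-dimensional inverse problems}, Proc. Japan Acad. Ser. A \textbf{64}
(1988).

\bibitem{Tat} Tataru, D., \emph{Unique continuation for solutions to PDE's;
between H\"ormander's theorem and Holmgren's theorem}, Comm. PDE \textbf{20}
(1995), 855--884.

\bibitem{Yan} Yan, L., \emph{Inverse boundary problems for biharmonic
operators in transversally anisotropic geometries}, SIAM J. Math. Anal.
\textbf{53} (2021), 6617--6653.

\bibitem{Zw} Zworski, M., \emph{Semiclassical analysis}, Graduate Studies in
Mathematics 138, Amer. Math. Soc., Providence, 2012.

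\end{thebibliography}

\end{document}
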